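# The monadic theory of ω₂ is undecidable in the constructible universe

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1975 Shelah conjectured that, if $V=L$, the monadic theory of $\omega_2$ is decidable. He also conjectured that the monadic theory of all well-orders is decidable if, in addition, there is no weakly compact cardinal. We refute both conjectures and determine the exact complexity. If $V=L$, the monadic theory of $\omega_2$ is many-one equivalent to the full second-order theory of $\omega_2$, and the monadic theory of well-orders is many-one equivalent to full second-order logic. The monadic theory of well-orders remains undecidable in every set-generic extension of $L$.

## 1. Introduction

Demri and Rabinovich [DR] proved that temporal logic with Until and Since is PSPACE-complete over the class of all ordinals. That logic has the expressive power of first-order logic. Their automata method descends from Büchi's work on a larger question: is the *monadic second-order* theory of the ordinals decidable? Write $\mathrm{MTh}(\alpha)$ for the monadic theory of $(\alpha,<)$.

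### Previous results

- Büchi proved that $\mathrm{MTh}(\alpha)$ is decidable for every $\alpha<\omega_2$; see [B], [BZ] and [S1].
- Shelah [S1] observed, using results of Jensen and Baumgartner, that ZFC does not determine $\mathrm{MTh}(\omega_2)$ if a weakly compact cardinal is consistent.
- Under the same consistency assumption, Gurevich, Magidor and Shelah [GMS] forced $\mathrm{MTh}(\omega_2)$ to have any prescribed Turing degree. They also forced it to interpret the second-order theory of $\omega_2$.
- Lifsches and Shelah [LS] forced $\mathrm{MTh}(\omega_2)$ to compute any given set of integers, without large cardinals.

These lower bounds add suitable stationary sets by forcing. They leave open the hope that the theory is decidable in the canonical model $L$. The first two conjectures of [S1] express this hope.

> **Conjecture A** ($V=L$). The monadic theory of $\omega_2$ (and even $\omega_n$) is decidable.
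>
> **Conjecture B** ($V=L$ + there is no weakly compact cardinal). The monadic theory of well-orders is decidable.

Shelah later asked whether the monadic theory of well-orders can be decidable at all [S2, Problem 2.7]. To my knowledge, neither conjecture has been settled before.

### New results

**Theorem 1** ($V=L$). *There is a computable map $\varphi\mapsto\varphi^*$ from sentences of set theory to monadic sentences of order such that:*

*(a) if an ordinal $\alpha$ satisfies $\varphi^*$, then $\lambda=\operatorname{cf}\alpha$ is uncountable and $L_{\lambda^+}\models\varphi$;*

*(b) if $\lambda$ is the successor of a regular uncountable cardinal and $L_{\lambda^+}\models\varphi$, then $\lambda\models\varphi^*$.*

**Corollary 2** ($V=L$).

1. *If $\lambda$ is the successor of a regular uncountable cardinal, then $\mathrm{MTh}(\lambda)$ is many-one equivalent to the full second-order theory of $(\lambda,<)$. This covers $\omega_n$ for all $n\ge2$.*
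2. *$\mathrm{MTh}(\alpha)$ is decidable if and only if $\alpha<\omega_2$.*
3. *The monadic theory of well-orders is many-one equivalent to the set of valid sentences of full second-order logic. So is validity over the ordinals for Until–Since temporal logic with propositional quantifiers.*

Thus both conjectures are false, and Büchi's theorem is optimal in $L$.

**Theorem 3.** *In every set-generic extension of $L$, the monadic theory of well-orders is undecidable.*

Whether some other model of ZFC makes that theory decidable is not settled here.

### Method and credits

We consider monadically definable algebras $\Delta(T)$, whose members are sets for which membership of a point $\delta$ can be read off a club below $\delta$. In $L$, monadic logic can quantify over normal ideals of these algebras of any fixed set-theoretic complexity (§§3–4). With such ideals we code $(L_{\lambda^+},\in)$ by the atoms of a generic quotient algebra (§§5–6). Finally, we give a monadic test for the correctness of a code (§7).

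Several ideas are adapted from elsewhere.

- Lemmas 7 and 8 combine Jensen's least-counterexample method with witness comparison in the style of Rosser and of Kripke's flexible predicates [K].
- Theorem 9, and the form of its induction, are modelled on the Ideal Definability Lemma of Harrington and Nies for computably enumerable sets [HN].
- The coding of edges is inspired by the undecidability proof for Boolean pairs in [BM].
- The use of forcing inside a monadic interpretation follows Gurevich and Shelah [GS].

## 2. Preliminaries

We assume $V=L$ except in the proof of Theorem 3. Let $\lambda$ be regular and uncountable, and put $H=L_{\lambda^+}=H_{\lambda^+}$. Every bounded subset of $\lambda$ lies in $L_\lambda$. Each $L_\gamma$ is an initial segment of the canonical well-order $<_L$, and each element of $H$ has at most $\lambda$ predecessors in $<_L$.

A subset of $H$ is $\Sigma_n$ if it is $\Sigma_n$-definable over $(H,\in)$ with parameters. These classes are closed under bounded quantification, since $H$ satisfies collection.

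**Null sets.** A subset of $\lambda$ is *null* if it is nonstationary. The terms "almost every" (a.e.), "almost disjoint", $\subseteq^*$ and $=^*$ all refer to null sets. Modulo null sets, a family $\{X_j:j<\lambda\}$ has a least upper bound, the diagonal union
$$\bigvee_j X_j=\{\delta:\exists j<\delta\ \ \delta\in X_j\}.$$
We use this notation for any family of at most $\lambda$ sets. Intersection distributes over it.

**Hulls.** For a relation $a\subseteq\lambda^k$ put $a{\restriction}\delta=a\cap\delta^k$. A *hull at* $\delta<\lambda$ is an $N\prec H$ with $N\cap\lambda=\delta$. Given finitely many elements of $H$, for a.e. $\delta$ there is a hull at $\delta$ containing them. If $N$ is a hull at $\delta$, then:

- $\delta$ belongs to every club of $\lambda$ in $N$, and hence to no null set in $N$;
- by condensation, the transitive collapse $\pi$ maps $N$ onto some $L_\gamma$;
- $\pi(\lambda)=\delta$, $\pi(L_\lambda)=L_\delta$, and $\pi(a)=a{\restriction}\delta$ for relations $a\in N$ on $\lambda$;
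- everything $<_L$-below $\pi(w)$ equals $\pi(w')$ for some $w'<_Lw$ in $N$.

**Cited facts.** We use GCH and the following facts about $L$. For the first two see [J] and [D]; for the third see [Je, Chapter 13].

- *Square.* For each infinite cardinal $\mu$ there are clubs $C_\beta\subseteq\beta$, for limit $\beta<\mu^+$, such that $\operatorname{otp}C_\beta\le\mu$ and $C_\gamma=C_\beta\cap\gamma$ for each limit point $\gamma<\beta$ of $C_\beta$.
- *Global square.* There are clubs $C_\beta\subseteq\beta$, for all singular limit ordinals $\beta$, such that $\operatorname{otp}C_\beta<\beta$, and each limit point $\gamma<\beta$ of $C_\beta$ is singular and has $C_\gamma=C_\beta\cap\gamma$.
- There is a sentence $\sigma$, including extensionality, whose transitive set models are, provably in ZFC, exactly the $L_\gamma$ with $\gamma$ a limit ordinal.

## 3. The algebras $\Delta(T)$

Fix a stationary set $S\subseteq\lambda$ of ordinals of uncountable cofinality. For $A\subseteq\lambda$ put
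$$[A]=\{\delta\in S: A\cap\delta\text{ contains a club of }\delta\}.$$
The sets $[A]$ and $[\lambda\setminus A]$ are disjoint. For $T\subseteq S$, let $\Delta(T)$ consist of those $X\subseteq T$ for which there is an $A$ with
$$X\subseteq^*[A]\qquad\text{and}\qquad T\setminus X\subseteq^*[\lambda\setminus A].$$
We then say that $A$ *represents* $X$.

The family $\Delta(T)$ is an algebra of subsets of $T$ containing the null ones. If $X\in\Delta(T)$ and $T'\subseteq T$, then $X\cap T'\in\Delta(T')$. "Club", "null" and "uncountable cofinality" are monadically expressible, so "$X\in\Delta(T)$" is a monadic formula in $X,T,S$. It is also $\Sigma_1$.

Call $S$ *suitable* if one of the following holds:

(i) $\lambda=\mu^+$ and $\operatorname{cf}\delta=\mu$ for a.e. $\delta\in S$;

(ii) a.e. $\delta\in S$ is a regular cardinal.

The main example is $\lambda=\omega_2$ with $S$ the set of points of cofinality $\omega_1$. Case (ii) is needed only so that Theorem 1(a) covers all ordinals. **Through Theorem 9 we assume that $S$ is suitable.**

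**Lemma 4.** *Let $X\subseteq T\subseteq S$. Let $\vec a$ be a finite tuple of relations on $\lambda$, and let $\varphi_0,\varphi_1$ be $\Sigma_1$ formulas. Suppose that for a.e. $\delta\in T$,*
$$\varphi_1(\delta,\vec a{\restriction}\delta)\iff\delta\in X,\qquad \varphi_0(\delta,\vec a{\restriction}\delta)\iff\delta\notin X.$$
*Then $X\in\Delta(T)$.*

*Proof.* By comparing $<_L$-least witnesses, we may assume that $\varphi_0$ and $\varphi_1$ never hold of the same arguments.

We define sets $x_\beta\subseteq\beta$ for limit $\beta<\lambda$. In case (ii) let $x_\beta=\beta$. In case (i) fix a square sequence for $\mu$ and surjections $e_\gamma:\mu\to\gamma$ for $0<\gamma<\lambda$, and let
$$x_\beta=\{e_\gamma(i): 0<\gamma\in C_\beta,\ i<\operatorname{otp}C_\beta\}.$$
For $\delta\in S$ put $\theta=\operatorname{cf}\delta$. For a.e. $\delta\in S$ we can enumerate $C_\delta$ (in case (i)) or $\delta$ (in case (ii)) increasingly as $\langle\beta_i:i<\theta\rangle$. The sets $x_{\beta_i}$, for limit $i<\theta$, then form a continuous increasing chain of sets of size $<\theta$ with union $\delta$. In case (i) this holds because $C_{\beta_i}=\{\beta_j:j<i\}$.

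Let $\bar\beta$ be the order type of $x_\beta$. Let $\vec a_\beta$ be the restriction of $\vec a$ to $x_\beta$, transferred to $\bar\beta$ by the order isomorphism. Put
$$A=\{\beta:\varphi_1(\bar\beta,\vec a_\beta)\}.$$

Suppose $\delta$ is as above and $\varphi_k(\delta,\vec a{\restriction}\delta)$ holds. Take a continuous increasing chain $\langle N_i:i<\theta\rangle$ of elementary submodels of $H$ of size $<\theta$. Choose it so that $N_0$ contains $\delta$, $\vec a{\restriction}\delta$ and a witness for $\varphi_k$, and so that $\delta\subseteq\bigcup_iN_i$.

For club many $i$ we have $N_i\cap\delta=x_{\beta_i}$. For these $i$, the collapse of $N_i$ sends $(\delta,\vec a{\restriction}\delta)$ to $(\bar\beta_i,\vec a_{\beta_i})$. So $\varphi_k(\bar\beta_i,\vec a_{\beta_i})$ holds by upward absoluteness. Thus $\delta\in[A]$ if $k=1$, and $\delta\in[\lambda\setminus A]$ if $k=0$. ∎

**Lemma 5.** *$\Delta(T)$ is closed under diagonal unions.*

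*Proof.* Let $A_j$ represent $X_j$ for $j<\lambda$. For a.e. $\delta\in T$, and all $j<\delta$ simultaneously, $\delta\in[A_j]$ if $\delta\in X_j$, and $\delta\in[\lambda\setminus A_j]$ otherwise. Apply Lemma 4 to $a=\{(j,\beta):\beta\in A_j\}$. Here $\varphi_1$ says that some $A_j$ with $j<\delta$ contains a club of $\delta$. The formula $\varphi_0$ says that there is a sequence $\langle c_j:j<\delta\rangle$ of clubs of $\delta$ with $c_j\cap A_j=\emptyset$. ∎

A *normal ideal* of $\Delta(T)$ is a nonempty subfamily closed under diagonal unions and, within $\Delta(T)$, downward under $\subseteq^*$. It may be improper. The normal ideal generated by a family consists of the $X\in\Delta(T)$ that are almost contained in a join of at most $\lambda$ generators. So a $\Sigma_n$ family, $n\geq1$, generates a $\Sigma_n$ ideal.

**Lemma 6.** *Assume case (i). Let $I$ be a normal ideal of $\Delta(S)$ and let $D\in\Delta(S)\setminus I$. Then $D$ has $\lambda^+$ pairwise almost disjoint subsets in $\Delta(S)\setminus I$. Such a family is uniformly definable over $(H,\in,I)$ from $D$ and $S$.*

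*Proof.* For $\mu<\delta<\lambda$, let $\nu(\delta)<\lambda$ be the least limit ordinal such that $L_{\nu(\delta)}$ contains a map from $\mu$ onto $\delta$. Let $k_\delta$ be the $<_L$-least map from $\mu$ onto $L_{\nu(\delta)}$. It is a $\Sigma_1$ function of $\delta$ and $\mu$. By Lemma 4, for $b\subseteq\lambda$ and $i<\mu$,
$$Q_{b,i}=\{\delta\in S:\delta>\mu,\ k_\delta(i)=b\cap\delta\}\in\Delta(S).$$

Suppose a hull at $\delta>\mu$ contains $b$. Its collapse contains $b\cap\delta$ but no map from $\mu$ onto $\delta$, so $b\cap\delta\in L_{\nu(\delta)}$. Hence $\bigvee_{i<\mu}Q_{b,i}=^*S$, and for each $b$ some $i$ has $D\cap Q_{b,i}\notin I$.

Take the least $i$ that works for $\lambda^+$ many $b$. The corresponding sets $D\cap Q_{b,i}$ have pairwise bounded intersections. ∎

## 4. Monadic definitions of ideals

For a limit ordinal $\delta\le\lambda$ and $A\subseteq\delta$, let $[A]^\delta$ be the set of $\gamma\in S\cap\delta$ such that $A$ contains a club of $\gamma$ belonging to $L_\delta$. Then $[A]^\lambda=[A]$. The definition is $\Delta_0$ in $A$, $S\cap\delta$ and $L_\delta$, so it is respected by the collapse of a hull.

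**Lemma 7.** *For each $T\subseteq S$ there are $T'\subseteq T$ and pairwise almost disjoint sets $U_b\in\Delta(T')$, for $b\subseteq\lambda$, such that:*

- *the map $b\mapsto U_b$ is $\Sigma_1$;*
- *$X\cap U_b$ is stationary for every $b$ and every stationary $X\in\Delta(T)$.*

*Proof.* We define a partial function $u$ on $T$, with $u(\delta)\subseteq\delta$, by recursion on $\delta$. We code $u$ by its domain and the relation $\{(\gamma,i):i\in u(\gamma)\}$.

Suppose $\delta\le\lambda$ is a limit ordinal and $u$ is determined below $\delta$. A *$\delta$-challenge* is a triple $(A,b,C)$ of subsets of $\delta$ such that:

- $C$ is club in $\delta$;
- $C\cap T\subseteq[A]^\delta\cup[\delta\setminus A]^\delta$;
- no $\gamma\in C\cap T\cap[A]^\delta$ has $u(\gamma)=b\cap\gamma$.

For $\delta\in T$, put $u(\delta)=b$ if there is a $\delta$-challenge $(A,b,C)$ such that $A$ contains a club of $\delta$, while for every $<_L$-earlier $\delta$-challenge $(A',b',C')$ the set $A'$ is disjoint from a club of $\delta$. There is at most one such challenge. If there is none, $u(\delta)$ is undefined. Let
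$$T'=\operatorname{dom}u,\qquad U_b=\{\delta\in T':u(\delta)=b\cap\delta\}.$$
These sets have pairwise bounded intersections, and $b\mapsto U_b$ is $\Sigma_1$.

For $\delta\in T$, the statement "$u(\delta)=v$" is $\Sigma_1$ in $\delta$, $v$ and the restrictions of $S,T,u$ to $\delta$. Indeed, it says that some limit level of $L$ contains these parameters, an appropriate challenge, and all the required clubs. Applying Lemma 4 to "$u(\delta)=b\cap\delta$" and "$\exists v\ne b\cap\delta\ (u(\delta)=v)$" gives $U_b\in\Delta(T')$.

Suppose that $X\cap U_b$ is null for some $b$ and some stationary $X\in\Delta(T)$. A set representing $X$ then yields a $\lambda$-challenge $(A,b,C)$ with $T\cap[A]$ stationary. Take the $<_L$-least challenge with this property. Choose $\delta\in T\cap[A]$ and a hull $N$ at $\delta$ containing this challenge and $S,T,u$.

The triple $(A\cap\delta,b\cap\delta,C\cap\delta)$ is a $\delta$-challenge. Every earlier $\delta$-challenge is the collapse of an earlier $\lambda$-challenge $(A',b',C')\in N$. By minimality $T\cap[A']$ is null. It belongs to $N$, so $\delta\notin[A']$. Since $\delta\in C'\cap T$, it follows that $\delta\in[\lambda\setminus A']$.

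The definition of $u$ now gives $u(\delta)=b\cap\delta$. But $\delta\in C\cap T\cap[A]$, contradicting the last clause in the definition of a challenge. ∎

**Lemma 8.** *For every $\Sigma_1$ normal ideal $I$ of $\Delta(T)$ there is $B\subseteq T$ such that*
$$I=\{X\in\Delta(T):X\cap B\text{ is null}\}.$$

*Proof.* Every element of $H$ is $\Sigma_1$-definable from a relation on $\lambda$ coding its transitive closure. So there are a $\Delta_0$ formula $\psi$ and a finite tuple $\vec p$ of relations on $\lambda$ such that, for $A\subseteq\lambda$,
$$T\cap[A]\in I\iff\exists y\in H\ \psi(A,y,\vec p,\lambda).$$

We define $B$ by recursion. Given $B\cap\delta$ for a limit $\delta\le\lambda$, a *$\delta$-request* is a triple in $H$ of one of the following two types, where $A\subseteq\delta$:

- $(0,A,y)$, where $\psi(A,y,\vec p{\restriction}\delta,\delta)$ holds;
- $(1,A,C)$, where $C$ is club in $\delta$ and $B\cap C\cap[A]^\delta=\emptyset$.

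For $\delta\in T$, call a $\delta$-request *active* if its set $A$ contains a club of $\delta$. Put $\delta\in B$ if and only if there is an active $\delta$-request and the $<_L$-least one has type 1.

*Claim.* If $w$ is a $\lambda$-request with set $A$, then $B\cap[A]$ is null and $T\cap[A]$ is almost contained in a member of $I$.

List the $\lambda$-requests $\le_Lw$ as $w_j$ ($j<\lambda$), allowing repetitions, and let $A_j$ be the set of $w_j$. Put $Z_j=T\cap[A_j]$ if $w_j$ has type 0, and $Z_j=\emptyset$ otherwise. Then $Z=\bigvee_jZ_j\in I$.

For a.e. $\delta\in T\cap[A]$ there is a hull at $\delta$ containing the list and $w,\vec p,S,T,B$. The collapse of $w$ is an active $\delta$-request. So the least active $\delta$-request is the collapse of some $w_j$ with $j<\delta$, and $\delta\in[A_j]$.

If $w_j=(1,A_j,C)$, then $\delta\in B$ by construction, and $\delta\in C$. This contradicts $B\cap C\cap[A_j]=\emptyset$. So $w_j$ has type 0, which gives $\delta\notin B$ and $\delta\in Z$. The claim follows.

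Now let $A$ represent $X\in\Delta(T)$, so that $X=^*T\cap[A]$. If $X\in I$, then $A$ occurs in a $\lambda$-request of type 0, and the claim shows that $X\cap B$ is null. If $X\cap B$ is null, then $A$ occurs in a $\lambda$-request of type 1, and the claim shows that $X\in I$. ∎

**Theorem 9 (ideal definability).** *For each odd $n$ there is a monadic formula $\iota_n(X,S,T,\vec P)$, independent of $\lambda$, such that for suitable $S$ and $T\subseteq S$:*

- *for every $\vec P$, the formula defines a normal ideal of $\Delta(T)$;*
- *every $\Sigma_n$ normal ideal of $\Delta(T)$ is defined by some $\vec P$.*

*Proof.* Let $\iota_1$ say that $X\in\Delta(T)$ and $X\cap P$ is null. It works by Lemma 8.

The parameters of $\iota_{n+2}$ specify a set $T'\subseteq T$ and two normal ideals $E,F$ of $\Delta(T')$, defined by $\iota_1$ and $\iota_n$ respectively. The formula says that $X\in\Delta(T)$ and
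$$\exists R\in E\ \ \forall R'\in E\quad (X\cap R')\setminus R\in F.\tag{1}$$
This family contains $\emptyset$ and is closed downward under $\subseteq^*$. If $R_j$ witnesses (1) for $X_j$, then $\bigvee_jR_j$ witnesses it for $\bigvee_jX_j$. So the family is a normal ideal.

Let $I=\{X:H\models\exists y\,\forall z\,\psi(X,y,z)\}$ be a normal ideal of $\Delta(T)$, with $\psi$ a $\Sigma_n$ formula. Take $T'$ and the sets $U_b$ from Lemma 7. For $\xi<\lambda^+$ write $W_\xi=U_b$, where $b$ is the $\xi$-th subset of $\lambda$ in $<_L$. The map $\xi\mapsto W_\xi$ is $\Sigma_1$. Put
$$I_\xi=\{X\in\Delta(T)\cap L_\xi: H\models\exists y\in L_\xi\ \forall z\in L_\xi\ \psi(X,y,z)\}.$$
The relation $X\in I_\xi$ is $\Sigma_n$.

Let $E$ be the normal ideal of $\Delta(T')$ generated by all the $W_\xi$. Let $F$ be the one generated by all $X\cap W_\xi$ with $X\in I_\xi$. They are $\Sigma_1$ and $\Sigma_n$ respectively, so suitable parameters define them. We check that (1) defines $I$.

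Suppose $X\in I$. There is $\eta<\lambda^+$ with $X\in I_\xi$ for all $\xi\ge\eta$. Let $R=\bigvee_{\xi<\eta}W_\xi$. Any $R'\in E$ is almost contained in some $\bigvee_jW_{\xi_j}$, and then
$$(X\cap R')\setminus R\ \subseteq^*\bigvee_{j:\ \xi_j\ge\eta}(X\cap W_{\xi_j})\in F.$$

Conversely, suppose $R$ witnesses (1) for $X\in\Delta(T)$. For all large $\xi$, the set $W_\xi$ is almost disjoint from $R$. Choose such a $\xi$ for which $L_\xi\prec H$ and $L_\xi$ contains the parameters of $\psi$. Then $I_\xi\subseteq I$.

Taking $R'=W_\xi$ gives $X\cap W_\xi\in F$. The generators of $F$ with an index other than $\xi$ are almost disjoint from $W_\xi$. So $X\cap W_\xi\subseteq^*Z$ for a join $Z$ of members of $I_\xi$, and $Z\in I$. Now $X\setminus Z\in\Delta(T)$ is almost disjoint from $W_\xi$, so it is null by Lemma 7. Hence $X\in I$. ∎

Suitability is itself monadically expressible.

**Lemma 10.** *A stationary set $S\subseteq\lambda$ of ordinals of uncountable cofinality is suitable if and only if it satisfies:*

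(†) *For every stationary $T\subseteq S$ there is $A\subseteq\lambda$ such that each stationary $X\in\Delta(T)$ has stationary intersection with both $[A]$ and $[\lambda\setminus A]$.*

*Proof.* If $S$ is suitable, apply Lemma 7 and let $A$ represent $U_\emptyset$ in $\Delta(T')$. Then $U_\emptyset\subseteq^*[A]$ and $U_\lambda\subseteq^*[\lambda\setminus A]$, so (†) holds.

Now assume (†). It suffices to show that the singular $\delta\in S$ with $(\operatorname{cf}\delta)^+<\lambda$ form a null set. This gives (i) if $\lambda$ is a successor cardinal, and (ii) otherwise.

Suppose they do not. Fix a global square sequence and let $c_\beta$ enumerate $C_\beta$ increasingly. By Fodor's lemma there are a stationary $T\subseteq S$ and an ordinal $\tau$ such that $\operatorname{otp}C_\delta=\tau$ for all $\delta\in T$, and $\theta=\operatorname{cf}\tau$ satisfies $\theta^+<\lambda$. Take $A$ from (†). Then $T\cap[A]$ is stationary.

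Fix a club $e\subseteq\tau$ of order type $\theta$. For each $\delta\in T\cap[A]$ there is a club $d\subseteq e$ with $c_\delta(i)\in A$ for all $i\in d$. Since $2^\theta=\theta^+<\lambda$, there is a single such $d$ for which
$$X=\{\delta\in T:c_\delta(i)\in A\text{ for all }i\in d\}$$
is stationary.

Let $A'$ be the set of singular limit $\beta<\lambda$ such that $c_\beta(i)\in A$ for all $i\in d\cap\operatorname{otp}C_\beta$. If $\delta\in X$, then all limit points of $C_\delta$ lie in $A'$. If $\delta\in T\setminus X$, then all sufficiently large ones lie outside $A'$. So $X\in\Delta(T)$. But $X\subseteq[A]$, contradicting the choice of $A$. ∎

## 5. Frames and their generic structures

A *frame* on $\lambda$ is a tuple $(S,T,J,J_1,J_2,K)$, where $S$ is suitable, $T\subseteq S$, the last four entries are normal ideals of $\Delta(T)$, and $T\notin J$. Put
$$\mathcal A=\Delta(S),\qquad \mathcal B=\Delta(T),\qquad \mathbb P=\{D\in\mathcal A:D\cap T\notin J\},$$
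and order $\mathbb P$ by inclusion. For $X,Y\in\mathcal B$, let $\operatorname{link}(X,Y)$ mean that some $D\in\mathcal A$ satisfies
$$D\cap T\notin J_1,\qquad (D\cap T)\setminus X\in J_1,\qquad (D\cap T)\setminus Y\in J_2.$$

Let $G\subseteq\mathbb P$ be generic over $V$. All the objects above, as well as $H$ and $\lambda^+$, keep their ground-model meaning. The family
$$\{X\in\mathcal B:X\cap D\in J\text{ for some }D\in G\}$$
is an ideal of $\mathcal B$. Write $X/G$ for the class of $X$ in the quotient algebra. Let $M_G$ be the set of atoms of this quotient, with the relation
$$a\mathrel\varepsilon b\iff \operatorname{link}(X,Y)\text{ for all }X,Y\in\mathcal B\text{ with }a\le X/G\text{ and }b\le Y/G.$$

A first-order statement about $M_G$ translates into a statement about the two-sorted structure $(\lambda,\mathcal P(\lambda)^V,<,\in)$ with predicates for the ideals and for $G$. Forcing for such statements is given by the usual recursion:

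- $D\Vdash G(X)$ iff $X\in\mathbb P$ and every condition below $D$ has an extension contained in $X$;
- any other atomic statement is forced iff it is true;
- $D\Vdash\neg\chi$ iff no condition below $D$ forces $\chi$;
- forcing commutes with $\wedge$ and $\forall$.

All quantifiers here range over ground-model points and sets. Therefore, **if the ideals are given by monadic formulas, then $D\Vdash\chi$ is a monadic formula, computable from $\chi$.** "It is forced" means that every condition forces the statement.

## 6. A frame that codes $H$

Let $\lambda=\mu^+$ with $\mu$ regular and uncountable, and let $S=\{\delta<\lambda:\operatorname{cf}\delta=\mu\}$. Apply Lemma 7 to $S$, and call the resulting subset $T$. Reindex the resulting family by the $<_L$-order isomorphism between $H$ and $\mathcal P(\lambda)$. We obtain a family $U_x\in\mathcal B$ ($x\in H$), definable over $H$. Its members are pairwise almost disjoint, and each meets every stationary member of $\mathcal A$ in a stationary set.

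We shall choose the ideals so that $x\mapsto U_x/G$ is an isomorphism from $(H,\in)$ onto $(M_G,\varepsilon)$.

### Positive pairs

A *selector* is a function $p$ on $H$ with $p(x)\in\mathcal B$ and $p(x)\subseteq U_x$, such that $p(x)=U_x$ for all but finitely many $x$. It is coded in $H$ by its exceptional values.

Let $\mathcal N(p)$ be the normal ideal of $\mathcal A$ generated by the sets $D$ such that $D\cap p(x)$ is null for some $x$. Call $(D,p)$ *positive* if $D\in\mathcal A\setminus\mathcal N(p)$. The pair $(S,\ x\mapsto U_x)$ is positive, because all generators of its ideal are null.

A *cover* is a sequence $\langle X_j:j<\lambda\rangle$ in $\mathcal B$ with $\bigvee_jX_j=^*T$.

**Lemma 11.** *Let $(D,p)$ be positive, let $x\in H$, and let $\langle X_j\rangle$ be a cover. Let $p_j$ be obtained from $p$ by replacing $p(x)$ with $p(x)\cap X_j$. Then $(D,p_j)$ is positive for some $j$.*

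*Proof.* Otherwise, for each $j$ we have $D\subseteq^*Z_j\cup Y_j$, where $Z_j\in\mathcal N(p)$ and $Y_j\cap p(x)\cap X_j$ is null. Put $Z=\bigvee_jZ_j\in\mathcal N(p)$. Then $(D\setminus Z)\cap p(x)\cap X_j$ is null for every $j$, so $(D\setminus Z)\cap p(x)$ is null. Thus $D\setminus Z$ is a generator of $\mathcal N(p)$. Hence $D\in\mathcal N(p)$, a contradiction. ∎

### A tree of positive pairs

We define positive pairs $(D_s,p_s)$ for all finite sequences $s$ from $H$, starting with $(S,\ x\mapsto U_x)$ at the empty sequence. Given $(D_s,p_s)$, Lemma 6 supplies $\lambda^+$ pairwise almost disjoint subsets of $D_s$ in $\mathcal A\setminus\mathcal N(p_s)$. Index them, using $<_L$, as $D^a$ ($a\in H$). Define the pair at $s^\frown a$ as follows.

- If $a=(0,x,\vec X)$ with $\vec X$ a cover, apply Lemma 11 to $(D^a,p_s)$, $x$ and $\vec X$, using the least possible $j$.
- If $a=(1,D)$ with $D\in\mathcal A$, take $(D^a\cap D,p_s)$ if it is positive, and $(D^a\setminus D,p_s)$ otherwise.
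- In all other cases take $(D^a,p_s)$.

Each step is a definable operation on elements of $H$, and the recursion runs along finite sequences. So the whole assignment is definable over $H$ with parameters, by a formula independent of $\lambda$.

An *edge letter* is a triple $(2,x,y)$ with $x\in y\in H$. A node $s$ is *plain* if it contains no edge letter. Otherwise it has *type* $(x,y)$, where $(2,x,y)$ is its first edge letter. The *status* of a node is "plain" or its type. Put
$$q(s,x)=D_s\cap p_s(x)\in\mathcal B.$$

The tree has the following properties.

**(T1)** Each $q(s,x)$ is a stationary subset of $U_x$. The sets $D_s$ and $q(s,x)$ decrease as $s$ is extended. If $s$ and $t$ are incomparable, then $D_s\cap D_t$ is null.

**(T2)** Given $x$ and a cover, each node has an extension $t$ of the same status with $q(t,x)$ inside a member of the cover. In particular, $q(t,x)$ can be made a subset of, or disjoint from, any given $X\in\mathcal B$.

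**(T3)** If $q(s,x)\subseteq^*D\in\mathcal A$, then $s$ has an extension $t$ of the same status with $D_t\subseteq D$.

**(T4)** If $q(t,x)\subseteq^*D_s$, then $t$ extends or equals $s$.

The first two are immediate. For (T3), take $t=s^\frown(1,D)$. The set $D_t$ cannot be disjoint from $D$, since $q(t,x)$ is stationary. For (T4), the nodes $s,t$ are comparable by (T1). If $t$ were a proper initial segment of $s$, choose a child $t'$ of $t$ incomparable with $s$. Then $q(t',x)\subseteq^*D_{t'}\cap D_s$, contradicting (T1).

### The ideals

For $X\in\mathcal B$ define:

- $X\notin J$ iff $q(s,x)\subseteq^*X$ for some plain $s$ and some $x\in H$;
- $X\notin J_1$ iff $q(s,x)\subseteq^*X$ for some $x,y$ and some $s$ of type $(x,y)$;
- $X\notin J_2$ iff $q(s,y)\subseteq^*X$ for some $x,y$ and some $s$ of type $(x,y)$.

These families are downward closed, contain the null sets, and omit $T$. To see that they are normal ideals, suppose $q(s,x)\subseteq^*\bigvee_jX_j$. Apply (T2) to a cover consisting of the $X_j$ and the complement of their join in $T$. We get $t$ of the same status with $q(t,x)$ inside a member of the cover. By (T1), that member is one of the $X_j$.

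Let $K$ be the normal ideal of $\mathcal B$ generated by all the $U_x$. We call $(S,T,J,J_1,J_2,K)$ the *standard frame*. **Fix an odd $m$, independent of $\lambda$, such that these four ideals are $\Sigma_m$.**

**Lemma 12.** *In the standard frame, $\operatorname{link}(X,Y)$ holds iff there is a node $s$ of some type $(x,y)$ with $q(s,x)\subseteq^*X$ and $q(s,y)\subseteq^*Y$.*

*Proof.* Given such an $s$, take $D=D_s$. Then $D\cap T\notin J_1$. Suppose $(D\cap T)\setminus X\notin J_1$, witnessed by a node $t$. By (T4), $t$ extends $s$, so it has type $(x,y)$. Then $q(t,x)$ is almost contained in $X$ and almost disjoint from $X$, which is impossible. So $(D\cap T)\setminus X\in J_1$. In the same way $(D\cap T)\setminus Y\in J_2$.

Conversely, let $D$ witness $\operatorname{link}(X,Y)$. Some $s$ of some type $(x,y)$ has $q(s,x)\subseteq^*D$. By (T3) and (T2), we may extend $s$ so that $D_s\subseteq D$, the set $q(s,x)$ is inside or disjoint from $X$, and $q(s,y)$ is inside or disjoint from $Y$. Disjointness would contradict $(D\cap T)\setminus X\in J_1$ or $(D\cap T)\setminus Y\in J_2$. ∎

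**Proposition 13.** *For the standard frame, it is forced that $x\mapsto U_x/G$ is an isomorphism from $(H,\in)$ onto $(M_G,\varepsilon)$.*

*Proof.* The sets $D_s$ with $s$ plain belong to $\mathbb P$, and they are dense by (T3). Let $g=\{s\text{ plain}:D_s\in G\}$. By (T1), $g$ is a chain. By genericity, it meets every ground-model dense subset of the tree of plain nodes.

*Each $U_x/G$ is an atom.* It is nonzero: every condition $D$ contains some $D_t$ with $t$ plain, so $U_x\cap D\supseteq q(t,x)$ is not in $J$.

For plain $s$ we have $(D_s\cap U_x)\setminus q(s,x)\in J$. Indeed, suppose this set almost contains $q(t,z)$. Then $t$ extends $s$ by (T4), and $z=x$ by almost disjointness. So $q(t,z)\subseteq q(s,x)$, a contradiction. Therefore
$$U_x/G=q(s,x)/G\qquad\text{for all }s\in g.$$
For any $X\in\mathcal B$, (T2) gives $s\in g$ with $q(s,x)$ inside or disjoint from $X$. So $U_x/G$ is an atom, and
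$$U_x/G\le X/G\iff q(s,x)\subseteq^*X\text{ for some }s\in g.\tag{2}$$
Different $x$ give different atoms, since the $U_x$ are almost disjoint.

*There are no other atoms.* Let $Z\in\mathcal B$. By (T4) and the definition of $J$, densely many plain nodes $s$ satisfy either $Z\cap D_s\in J$ or $q(s,x)\subseteq^*Z$ for some $x$. So either $Z/G=0$ or $Z/G$ lies above some $U_x/G$.

*The relation is correct.* Suppose $x\in y$, $U_x/G\le X/G$ and $U_y/G\le Y/G$. By (2), a single $s\in g$ has $q(s,x)\subseteq^*X$ and $q(s,y)\subseteq^*Y$. Lemma 12, applied to $s^\frown(2,x,y)$, gives $\operatorname{link}(X,Y)$. Hence $U_x/G\mathrel\varepsilon U_y/G$.

Conversely, $U_x/G\mathrel\varepsilon U_y/G$ implies $\operatorname{link}(U_x,U_y)$. By almost disjointness, the node supplied by Lemma 12 has type $(x,y)$. So $x\in y$. ∎

This already yields undecidability, by the argument in the proof of Theorem 3 below. For the exact complexity we must eliminate the parameters.

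## 7. Recognizing correct frames

Let $\lambda$ again be any regular uncountable cardinal. Consider frames whose four ideals are defined by $\iota_m$. By Lemma 10 and Theorem 9, "these parameters define a frame" is a monadic statement.

For $X,Y\in\mathcal B$, write $X\lhd Y$ if it is forced that, for all atoms $a,b$,
$$a\mathrel\varepsilon b\ \text{ and }\ b\le Y/G\quad\Longrightarrow\quad a\le X/G.$$
Call a normal ideal $I$ of $\mathcal B$ *progressive* if $X\in I$ and $X\lhd Y$ imply $Y\in I$.

A *derivation* is a sequence $\langle Y_\alpha:\alpha<\eta\rangle$ in $\mathcal B$, with $\eta<\lambda^+$, such that for each $\alpha$,
$$Y_\alpha\subseteq^*\bigvee_{\beta<\alpha}Y_\beta\qquad\text{or}\qquad Y_\beta\lhd Y_\alpha\text{ for some }\beta<\alpha.$$
Let $I_0$ be the set of all terms of derivations. Since $\lambda$ derivations can be concatenated into one, $I_0$ is a progressive normal ideal.

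Derivations are elements of $H$, and $\lhd$ is given by a fixed monadic formula. So there is an odd $n$, independent of $\lambda$ and of the frame, such that $I_0$ is $\Sigma_n$. Fix this $n$.

Call the frame *correct* if it satisfies the following four conditions. By §5, each is monadically expressible.

**(C1)** For every $Z\in\mathcal B\setminus J$, some condition forces $Z/G\ne0$.

**(C2)** It is forced that $M_G$ is nonempty and satisfies $\sigma$.

**(C3)** For every progressive ideal $I$ of $\mathcal B$ defined by $\iota_n$, it is forced that each atom lies below $X/G$ for some $X\in I$.

**(C4)** For every $X\in K$ there is $Y\in K$ for which it is forced that $Y/G$ is an atom and that $a\mathrel\varepsilon Y/G$ for all atoms $a\le X/G$.

**Proposition 14.** *The standard frame is correct.*

*Proof.* Its ideals are defined by $\iota_m$, by Theorem 9.

For (C1), take a plain $s$ and an $x$ with $q(s,x)\subseteq^*Z$. By (2), $D_s$ forces $Z/G\neq0$. Condition (C2) follows from Proposition 13.

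For $y\in H$ put $X_y=\bigvee_{x\in y}U_x$; this is defined because $|y|\le\lambda$. The atoms below $X_y/G$ are exactly the $U_x/G$ with $x\in y$. So $X_y\lhd U_y$. By $\in$-induction, every progressive normal ideal contains every $U_y$. This gives (C3).

Every $X\in K$ is almost contained in some $X_y$. Then $Y=U_y$ witnesses (C4). ∎

**Proposition 15.** *For every correct frame on $\lambda$, it is forced that $(M_G,\varepsilon)\cong(H,\in)$.*

*Proof.* We first show:

(3) If $Y,X_j\in\mathcal B$ and $Y\subseteq^*\bigvee_jX_j$, then it is forced that every atom below $Y/G$ lies below some $X_j/G$.

Suppose $D$ forces that $Z/G$ is an atom below $Y/G$. Then $Z\cap Y\cap D\notin J$. By normality, $W=Z\cap X_j\cap D\notin J$ for some $j$. By (C1), some $D'$ forces $W/G\ne0$. In particular $W\cap D'\notin J$, so $D\cap D'$ is a condition. It forces that the atom $Z/G$ meets $X_j/G$, and hence lies below it. Statement (3) follows by density.

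Now let $\langle Y_\alpha\rangle$ be a derivation. By induction on $\alpha$, every atom below $Y_\alpha/G$ is in the well-founded part of $M_G$ and has rank at most $\alpha$. For the first kind of step use (3), and for the second use the definition of $\lhd$.

By Theorem 9, $I_0$ is defined by $\iota_n$, so (C3) applies to it. Therefore $M_G$ is well-founded in $V[G]$, and all its ranks are below the ground-model ordinal $\lambda^+$.

In the ground model, use (C4) to choose $Y_\alpha\in K$ recursively for $\alpha<\lambda^+$, taking $X=\bigvee_{\beta<\alpha}Y_\beta$ at stage $\alpha$. The $Y_\alpha/G$ are atoms, and $Y_\beta/G\mathrel\varepsilon Y_\alpha/G$ whenever $\beta<\alpha$. So the ranks are unbounded in $\lambda^+$.

By (C2), $M_G$ collapses to some $L_\gamma$. The ranks of elements of $L_\gamma$ are exactly the ordinals below $\gamma$. Hence $\gamma=\lambda^+$. ∎

## 8. Proofs of the main results

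**Proof of Theorem 1.** Let $\varphi'$ be the monadic sentence "some parameters define a correct frame for which it is forced that $M_G\models\varphi$".

By Proposition 15, if a regular uncountable $\lambda$ satisfies $\varphi'$, then $L_{\lambda^+}\models\varphi$. By Propositions 13 and 14, the converse holds when $\lambda$ is the successor of a regular uncountable cardinal.

Let $\varphi^*$ say that the order has uncountable cofinality and that every cofinal subset, with the induced order, satisfies $\varphi'$. An ordinal $\alpha$ has a cofinal subset of order type $\operatorname{cf}\alpha$, which gives (a). Every cofinal subset of a regular $\lambda$ has order type $\lambda$, which gives (b). ∎

**Proof of Corollary 2.**

(1) Theorem 1 reduces the first-order theory of $L_{\lambda^+}$ to $\mathrm{MTh}(\lambda)$, which is a fragment of the second-order theory of $\lambda$. That theory reduces in turn to the first-order theory of $L_{\lambda^+}$. Indeed, $\lambda$ is the largest cardinal of $L_{\lambda^+}$, and all relations on $\lambda$ belong to $L_{\lambda^+}$.

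(2) Decidability below $\omega_2$ is Büchi's theorem. The order type $\omega_1$ is monadically definable, as the least ordinal of uncountable cofinality. So in any $\alpha>\omega_2$, the point $\omega_2$ is definable as the least point of uncountable cofinality with no cofinal subset of type $\omega_1$. Thus $\mathrm{MTh}(\omega_2)$ reduces to $\mathrm{MTh}(\alpha)$.

(3) Given a second-order sentence $\chi$, let $\varphi_\chi$ be the set-theoretic sentence "$\chi$ has a model". The structure $L_{\lambda^+}$ contains all relations on each of its elements. So it satisfies $\varphi_\chi$ iff $\chi$ has a model of size at most $\lambda$. By Theorem 1, $\chi$ is satisfiable iff $\varphi_\chi^*$ holds in some ordinal. Negating gives the reduction between validity problems. The reverse reduction is immediate, since well-ordering is second-order expressible.

Monadic logic and Until–Since logic with propositional quantifiers translate effectively into each other over ordinals. For the translation into temporal logic, set variables become propositions, and point variables become propositions true at exactly one position. ∎

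**Proof of Theorem 3.** Let $V$ be a generic extension of $L$ by a forcing of $L$-cardinality at most $\rho$, where $\rho$ is an infinite cardinal of $L$. Then $V=L[a]$ for some $a\subseteq\rho$.

Put $\mu=(\rho^+)^L$ and $\lambda=(\rho^{++})^L$. By the chain condition, $\mu$ is regular and $\lambda=\mu^+$ in $V$. The square sequence of $L$ for $\mu$ remains a square sequence. Also $H_\lambda=L_\lambda[a]$ and $H_{\lambda^+}=L_{\lambda^+}[a]$. Every elementary submodel of $L_{\lambda^+}[a]$ that includes $(\rho+1)\cup\{a\}$ collapses to some $L_\gamma[a]$, and the collapse fixes $a$.

Take $S=\{\delta<\lambda:\operatorname{cf}\delta=\mu\}$ and make three changes in the preceding arguments:

- use the hierarchy $L_\gamma[a]$ and its canonical well-order;
- allow $a$ as a fixed parameter in all set-theoretic formulas;
- require all elementary submodels to include $(\rho+1)\cup\{a\}$, which is possible in Lemma 4 because $\rho<\mu$.

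Lemmas 4–8, Theorem 9 and §§5–6 use only the facts just listed, so their proofs apply. Thus there is a frame on $\lambda$, with monadically defined ideals, for which $M_G\cong H_{\lambda^+}$ is forced. Fix the monadic formulas defining it.

For a sentence $\varphi$ of set theory, let $\varphi^\circ$ be the monadic sentence saying that, for all values of the parameters, every condition forces:

> if the formulas for $M_G$ define a nonempty structure, with the formula for equality defining a congruence, then this structure satisfies $\varphi$.

In any ordinal and for any parameters, the formula for $\mathbb P$ defines some family of sets ordered by inclusion. So $\varphi^\circ$ holds in every ordinal if $\varphi$ is logically valid. If $\varphi^\circ$ holds in every ordinal, our frame shows that $H_{\lambda^+}\models\varphi$. Therefore the set
$$\Gamma=\{\varphi:\varphi^\circ\text{ holds in every ordinal}\}$$
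contains all logical validities and only sentences true in $H_{\lambda^+}$.

Let $Q'$ be a sentence saying that the usual interpretation of arithmetic in set theory gives a model of Robinson's arithmetic $Q$. It is true in $H_{\lambda^+}$. For an arithmetic sentence $\vartheta$, let $\vartheta'$ be its translation. The set $\{\vartheta:(Q'\to\vartheta')\in\Gamma\}$ contains every theorem of $Q$ and no sentence refutable in $Q$. These two sets of sentences are recursively inseparable. So $\Gamma$ is undecidable, and so is the monadic theory of well-orders. ∎
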